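\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\title[Wasserstein Limits for fBm on a Flat Torus]{Exact Wasserstein Limits for Fractional Brownian Motion on a Flat Torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

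\begin{document}

\begin{abstract}
We prove that the rescaled $p$-Wasserstein distance between the empirical measure of a fractional Brownian motion on $\T^d$ and the uniform measure converges, for every dimension $d$, every Hurst index $H$ and every $1\le p<\infty$, and we identify the limit. For $d<2+1/H$ the convergence is in law, to a negative Sobolev norm of a Gaussian field. For $d\ge 2+1/H$ it is almost sure. The limit is then the value of a martingale control problem if $d=2+1/H$, and is given by the stationary transport cost of a fractional analogue of Brownian interlacements if $d>2+1/H$. All moments converge. This answers a question of Huesmann, Mattesini and Trevisan and proves a conjecture of Mariani and Trevisan for all $p\ge1$.
\end{abstract}

\maketitle

\section{Introduction}

The empirical measure of a process records the fraction of time that it spends in each part of its state space. For an ergodic process it approaches the invariant measure, and the Wasserstein distance $W_p$ tells how far mass has to travel to remove the remaining discrepancy. Once the order of this distance is known, one asks whether the rescaled distance has a limit.

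\medskip
We study this question for a $d$-dimensional fractional Brownian motion (fBm) $B$ with Hurst index $H\in(0,1)$, projected on $\T^d=\R^d/\Z^d$. Put $\alpha=1/H$, write $1$ for the uniform probability on $\T^d$, and let
\[
\mu_T=\frac1T\int_0^T\delta_{B_t}\dd t,\qquad
r_T=\begin{cases}T^{-1/2}&\text{if }d<2+\alpha,\\ (\log T/T)^{1/2}&\text{if }d=2+\alpha,\\ T^{-1/(d-\alpha)}&\text{if }d>2+\alpha.\end{cases}
\]
Huesmann, Mattesini and Trevisan \cite[Theorem 1.1]{HMT} proved that, for $1\le p<\infty$, some $C=C(d,H,p)$ and all large $T$,
\begin{equation}\label{eq:HMT}
C^{-1}r_T^p\le \Ex\big[W_p^p(\mu_T,1)\big]\le Cr_T^p .
\end{equation}
They asked whether the rescaled expectation converges, and whether there is an almost sure version of their result. We answer both questions in the whole range of \eqref{eq:HMT}.

\subsection*{Main result}
Each regime has its own limiting object.

\emph{A Gaussian field.} Let $\Xi$ be the centered Gaussian distribution on $\T^d$ with
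\[
\Ex[\Xi(f)^2]=\sigma^2\sum_{\xi\ne0}\frac{|\hat f(\xi)|^2}{|\xi|^{\alpha}},\qquad
\sigma^2=\int_\R e^{-2\pi^2|t|^{2H}}\dd t=\frac{2\Gamma(1+\alpha/2)}{(2\pi^2)^{\alpha/2}} .
\]
For a distribution $g$ of mean zero, and $1/p+1/p'=1$, we set
\[
\|g\|_{-1,p}=\sup\{g(\phi):\ \phi\in C^\infty(\T^d),\ \|\nabla\phi\|_{L^{p'}}\le1\}.
\]

\emph{A control problem.} Let $\nu$ be the uniform probability on an open hemisphere $\Sp_+\subset\Sp^{d-1}$. Let $\sW$ be a real white noise on $[0,1]\times\Sp_+$ with intensity $\mathrm dt\,\nu(\mathrm d\theta)$, with its natural filtration in $t$. For a predictable $\R^d$-valued integrand $a=a_t(\theta)$, write $\sW(a)$ for its It\^o integral and $[a]=(\iint|a|^2\dd t\dd\nu)^{1/2}$. Define
\begin{equation}\label{eq:kappa}
\kappa_{d,p}=\inf\big\{\|\sW(a)\|_{L^p(\PP)}:\ [a]\in L^\infty(\PP),\ a_t(\theta)\cdot\theta=1\big\}.
\end{equation}

\emph{A random measure.} For $d>2+\alpha$, let $\cI$ be the random measure on $\R^d$ for which the joint cumulant of $\cI(f_1),\dots,\cI(f_m)$ is
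\begin{equation}\label{eq:cumulants}
\mathsf k(f_1,\dots,f_m)=\sum_{\tau\in\mathcal S_m}\int_{0=t_1<\dots<t_m}\int_{\R^d}\Ex\Big[\prod_{j=1}^mf_{\tau(j)}(x+B_{t_j})\Big]\dd x\dd t_2\cdots\mathrm dt_m ,
\end{equation}
where $\mathcal S_m$ is the symmetric group. Existence and uniqueness in law are shown in Proposition~\ref{prop:local}. For $H=1/2$ this is the occupation measure of Sznitman's Brownian interlacements \cite{Sz}, at unit intensity.

A \emph{stationary coupling} of a stationary random measure $\omega$ is a random measure $\pi$ on $\R^d\times\R^d$ whose law is invariant under the shifts $(x,y)\mapsto(x+z,y+z)$, whose first marginal has the law of $\omega$, and whose second marginal is Lebesgue measure (compare \cite{HS}). With $Q_R=[-R/2,R/2]^d$, the stationary cost and the cost in a cube are
\[
\mathsf c_p(\omega)=\inf_\pi\Ex\int_{\R^d\times Q_1}|x-y|^p\dd\pi,\qquad
\cC_R(\omega)=\frac1{R^{d}}W_p^p\Big(\omega|_{Q_R},\frac{\omega(Q_R)}{R^d}1_{Q_R}\Big).
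\]

\begin{theorem}\label{thm:main}
Let $d\ge1$, $H\in(0,1)$ and $1\le p<\infty$. As $T\to\infty$,
\[
\frac{W_p(\mu_T,1)}{r_T}\longrightarrow
\begin{cases}
\|\Xi\|_{-1,p}&\text{in law, if } d<2+1/H,\\
(2\pi)^{-d/4}\kappa_{d,p}&\text{almost surely, if } d=2+1/H,\\
\mathsf c_p(\cI)^{1/p}&\text{almost surely, if } d>2+1/H,
\end{cases}
\]
and all moments converge. In particular, $\Ex[W_p^p(\mu_T,1)]/r_T^p$ has a limit in $(0,\infty)$. The first case also holds for $p=\infty$. In the third case,
\begin{equation}\label{eq:cubes}
\mathsf c_p(\cI)=\lim_{R\to\infty}\Ex[\cC_R(\cI)].
\end{equation}
\end{theorem}

The first limit is not deterministic, so a law of large numbers holds exactly when $d\ge2+1/H$. For $p=2$ the first two constants are explicit:
\begin{gather*}
T\,\Ex[W_2^2(\mu_T,1)]\to\frac{\sigma^2}{4\pi^2}\sum_{\xi\neq0}|\xi|^{-2-\alpha}\quad\text{if }d<2+\alpha,\\
\frac{T}{\log T}W_2^2(\mu_T,1)\to(2\pi)^{-d/2}\quad\text{if }d=2+\alpha.
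\end{gather*}
In the critical dimension one also has $1\le\kappa_{d,p}^2\le(d-2)/(d-3)$ for all $p\ge2$, see Remark~\ref{rem:kappa}.

\medskip
To our knowledge, within the range of \eqref{eq:HMT} a limit was known only for $H=1/2$ and $p=2$. The case $d\le3$ is due to Wang and Zhu \cite{WZ} and the case $d=4$ to Trevisan, Wang and Zhu \cite{TWZ}, both on general closed manifolds. For $H=1/2$ and $d\ge5$, Mariani and Trevisan \cite{MT} proved that the limit on the right of \eqref{eq:cubes} exists and bounds $\limsup\Ex[W_p^p(\mu_T,1)]/r_T^p$ from above. They conjectured that this bound is the true limit, and that the cost concentrates, which they proved for small $p$. The method of Goldman, Huesmann and Trevisan \cite{GHT} for the quadratic cost applies to Brownian occupation measures. Theorem~\ref{thm:main} gives both conjectures for every $p\ge1$. For $H\ne1/2$, the later work \cite{LW} extends the rates in \eqref{eq:HMT} to subordinated processes.

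\subsection*{Comments on proof technique}
We start from the Fourier expansion and the use of local non-determinism in \cite{HMT}. We turn their upper bound on mixed moments into an asymptotic factorization, with an error that is uniform in the frequencies. This takes the place of the Markov property. It also gives a strong law for spatial averages of polynomials in the smoothed empirical measure, so no concentration inequality for $W_p$ is needed.

For $d\le2+\alpha$ we linearize the transport problem, following the PDE approach of \cite{AST,AVT}. Problem \eqref{eq:kappa} is the $d$-dimensional form of the variational martingale problem of Armegioiu, Goldman, Grotto and Trevisan \cite{AGGT} for the matching of i.i.d.\ points on $\T^2$. Its duality and the use of a sharp Lipschitz truncation for $p=1$ also appear there, and \cite{HWWM} gives an almost sure result for i.i.d.\ points and $p=1$. These works use Wiener chaos and a central limit theorem for sums of independent vectors. We instead build fluxes and test functions from finitely many separated frequency bands, which requires only the joint distribution of finitely many fields at one point.

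For $d>2+\alpha$, subadditivity as in \cite{GT,MT} bounds the cost from above by the cost in cubes. Compactness as in \cite{HS,HW} bounds it from below by the stationary cost. Proposition~\ref{prop:cube} closes the gap. For the Poisson process and $p\ne2$ the corresponding equality is left open by Huesmann and Wachtel \cite{HW}, and our argument settles that case too (Remark~\ref{rem:poisson}).

\subsection*{Open questions}
\begin{enumerate}
\item We do not treat $p=\infty$ when $d\ge2+1/H$. As $\kappa_{d,p}$ is bounded in $p$, it is natural to ask whether $W_\infty(\mu_T,1)$ is still of order $r_T$ in the critical dimension.
\item We have no closed formula for $\mathsf c_p(\cI)$, or for $\kappa_{d,p}$ with $p\neq2$, and the proof gives no rate of convergence.
\end{enumerate}

\subsection*{Structure of the paper}
Section~\ref{sec:notation} collects preliminaries. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}, using one general result on stationary couplings whose independent proof occupies Section~\ref{sec:cube}.

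\section{Notation and preliminary results}\label{sec:notation}

We write $\|\cdot\|_q$ for the norm of $L^q(\T^d)$ and identify measures with their densities. Constants in $\lesssim$ and $O(\cdot)$ may depend on $d$, $H$, exponents, orders of moments and fixed test functions. They never depend on times, frequencies or the scales $N,L,R$ used below. In almost sure statements, constants in $O(\cdot)$ may be random.

\subsection{Fourier analysis}
We use $\hat f(\xi)=\int e^{-2\pi i\xi\cdot x}f(x)\dd x$ on both $\T^d$ and $\R^d$. Fix an even probability density $\psi\in C_c^\infty(\R^d)$. For $N\ge1$, let $\psi_N$ be the periodization of $N^d\psi(N\cdot)$. Its Fourier coefficients are $\hat\psi(\xi/N)$, and
\begin{equation}\label{eq:smooth}
W_\infty(\mu_T,\psi_N*\mu_T)\lesssim1/N .
\end{equation}

Put $w(\eta)=|\eta|^{-\alpha}$ for $\eta\ne0$ and $w(0)=0$. A \emph{majorant} of a real function $f$ on $\T^d$ is an even summable $F:\Z^d\to[0,\infty)$ with $F(0)=0$ and $|\hat f|\le F$. We set
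\[
V(F)=\sum_\eta F(\eta)^2w(\eta),\qquad K(F)=\sup_{\zeta\in\Z^d}\sum_\eta F(\eta-\zeta)w(\eta).
\]
Vector and matrix valued functions are treated componentwise. Let $S_b(N)=\sum_{0<|\xi|\le N}|\xi|^{-b}$.

\begin{lemma}\label{lem:VK}
Let $a\ge0$, $N\ge1$ and $F(\xi)=|\xi|^{-a}F_0(\xi)$ for $\xi\neq0$, where $0\le F_0\lesssim1$ and $\sum F_0\lesssim N^d$. Then $V(F)\lesssim S_{2a+\alpha}(N)$ and $K(F)\lesssim S_{a+\alpha}(N)$.
\end{lemma}

\begin{proof}
For $b>0$, splitting at $|\eta|=N$ gives
\[
\sum_{\eta\ne0}F_0(\eta-\zeta)|\eta|^{-b}\lesssim S_b(N)+N^{d-b}\lesssim S_b(N),
\]
uniformly in $\zeta$. This bounds $V$. For $K$, use also $|\eta-\zeta|^{-a}|\eta|^{-\alpha}\le|\eta-\zeta|^{-a-\alpha}+|\eta|^{-a-\alpha}$.
\end{proof}

\subsection{Wasserstein distance}
As usual, $W_p^p(\mu,\mu')$ is the minimum of $\int\dist(x,y)^p\dd\pi$ over the couplings $\pi$ of two measures of equal mass, and $W_\infty=\lim_{p\to\infty} W_p$. The next estimates are variants of those in \cite{Le,Pe,AVT}. Part (c) rests on a truncation in the spirit of \cite{Mu}.

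\begin{lemma}\label{lem:transport}
Let $1\le p<\infty$ and $\delta\in(0,1)$. On $\T^d$, let $\rho$ be a continuous probability density, $j\in L^p$ a vector field with $\dv j=\rho-1$, and $\phi$ a smooth function. Write $W_p=W_p(\rho,1)$.
\begin{enumerate}
\item[(a)] $W_p\le p\|j\|_p$ and $W_p^p\le(1+\delta)\|j\|_p^p+C_\delta\|\rho-1\|_2\|j\|_{2p}^p$.
\item[(b)] If $p>1$, then $|\int\phi(\rho-1)|\le W_p\big(\|\nabla\phi\|_{p'}^{p'}+\|\rho-1\|_2\|\nabla\phi\|_{2p'}^{p'}\big)^{1/p'}$.
\item[(c)] $|\int\phi(\rho-1)|\le(1+\delta)W_1+C_\delta\|(|\nabla\phi|-1)_+\|_2\|j\|_2$.
\item[(d)] $(\min\rho)W_p\le\|\rho-1\|_{-1,p}\le(\max\rho)W_p$, also for $p=\infty$.
\end{enumerate}
Moreover, if $g\ge0$ is a bounded function on a cube $Q\subset\R^d$ with mean $\bar g>0$, then
\begin{equation}\label{eq:cube-pde}
W_p(g,\bar g1_Q)\le p\,\bar g^{-1/p'}\sup\Big\{\int_Q\phi(g-\bar g):\ \phi\in C^\infty(Q),\ \|\nabla\phi\|_{L^{p'}(Q)}\le1\Big\}.
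\end{equation}
\end{lemma}

\begin{proof}
For $p=1$, (a), (d) and \eqref{eq:cube-pde} follow from Kantorovich duality. Let $p>1$.

For an increasing Lipschitz bijection $\lambda$ of $[0,1]$, the densities $\lambda(t)+(1-\lambda(t))\rho$ solve the continuity equation with flux $\lambda'j$. The Benamou--Brenier inequality \cite[Chapter 8]{AGS} gives
\[
W_p^p\le\int|j|^ph(\rho),\qquad h(u)=\int_0^1(\lambda')^p\big(\lambda+(1-\lambda)u\big)^{1-p}\dd t .
\]
For $\lambda=t^p$ we have $h\le p^p$. For $\lambda=\min\{t,\varepsilon^{1-p}t^p\}$ we have $h(1)\le1+p^p\varepsilon$ and $h(0)<\infty$. As $h$ is convex and decreasing, $h(u)\le h(1)+h(0)|u-1|$. This proves (a). By the Hahn--Banach theorem, $j$ can be chosen with $\|j\|_p=\|\rho-1\|_{-1,p}$, and then $\lambda=t$ gives the first inequality in (d). The same argument with $\lambda=t^p$ and a flux supported in $Q$ gives \eqref{eq:cube-pde}.

Next, lift an optimal plan to a periodic measure $\pi$ on $\R^d\times\R^d$, carried by pairs for which $|x-y|$ is the distance on the torus. Let $\rho_t$ be its image under $(1-t)x+ty$. The lifted plan is cyclically monotone for $|x-y|^p$, so its restriction to $x\in Q_n$ is optimal. The marginals of this restriction are $\rho1_{Q_n}$ and a density bounded by $1$. For $1<q<\infty$ the functional $\int\rho^q$ is convex along $W_p$-geodesics in $\R^d$ \cite[Proposition 9.3.9]{AGS}. The geodesic of the restricted plan equals $\rho_t$ on $Q_{n-2}$. Letting $n\to\infty$ we get $\|\rho_t\|_q\le\|\rho\|_q$. In particular $\|\rho_t-1\|_2\le\|\rho-1\|_2$ and $\rho_t\le\max\rho$. H\"older's inequality along the segments $[x,y]$ gives
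\[
\Big|\int\phi(\rho-1)\Big|\le W_p\Big(\int_0^1\int_{\T^d}|\nabla\phi|^{p'}\rho_t\dd t\Big)^{1/p'} .
\]
This yields (b) and the second inequality in (d). Letting $p\to\infty$ gives (d) for $p=\infty$.

For (c), let $u$ be the Hardy--Littlewood maximal function of $g=(|\nabla\phi|-1)_+$. Integrate $|\nabla\phi|\le1+g$ along $[x,z]\cup[z,y]$, and average over $z$ in the ball of radius $\delta|x-y|/4$ about $(x+y)/2$. The average of $\int_{[x,z]}g$ is at most a constant, depending on $\delta$, times $\int_{|v|\le2|x-y|}g(x+v)|v|^{1-d}\dd v\lesssim|x-y|u(x)$. Hence
\[
|\phi(x)-\phi(y)|\le|x-y|\big(1+\delta/2+C_\delta u(x)+C_\delta u(y)\big).
\]
So $\phi$ agrees on $A=\{4C_\delta u\le\delta\}$ with a $(1+\delta)$-Lipschitz function $\tilde\phi$ on $\T^d$. Almost everywhere, $|\nabla(\phi-\tilde\phi)|\le(g+3)1_{A^c}$, and the maximal inequality gives $\|\nabla(\phi-\tilde\phi)\|_2\le C'_\delta\|g\|_2$. Now use Kantorovich duality for $\tilde\phi$, and integrate $\phi-\tilde\phi$ by parts against $\dv j$.
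\end{proof}

\subsection{Fractional Brownian motion}
The coordinates of $B$ are independent continuous centered Gaussian processes that vanish at $0$ and have increments of variance $|t-s|^{2H}$. For $\eta\in(\R^d)^{m-1}$ and $t_1<\dots<t_m$, put $s_j=t_{j+1}-t_j$ and
\[
E(\eta,s)=\Ex\exp\Big(2\pi i\sum_{j=1}^{m-1}\eta_j\cdot(B_{t_{j+1}}-B_{t_j})\Big).
\]
We use local non-determinism \cite[Section 2]{Xi} in two forms. First, given $(B_u)_{u\le s}$, the vector $B_t$ is Gaussian with covariance at least $c(t-s)^{2H}\mathrm{Id}$. Second, for some $c_m>0$,
\begin{equation}\label{eq:LND}
0<E(\eta,s)\le\exp\Big(-c_m\sum_j|\eta_j|^2s_j^{2H}\Big).
\end{equation}
Thus, if no $\eta_j$ vanishes,
\[
\Theta(\eta):=\int_{(0,\infty)^{m-1}}E(\eta,s)\dd s\lesssim\prod_jw(\eta_j).
\]
Finally, the increments of one coordinate over two intervals $I,I'$ at distance $D>0$ have covariance
\begin{equation}\label{eq:cov}
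H(2H-1)\int_I\int_{I'}|t-t'|^{2H-2}\dd t'\dd t=O\big(|I||I'|D^{2H-2}\big).
\end{equation}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We first prove moment estimates and a strong law for the random functions
\[
X_If(x)=\int_If(x-B_t)\dd t,\qquad X_Tf=X_{[0,T]}f=Tf*\mu_T,
\]
where $I$ is a time interval. We then treat the three regimes in turn.

\subsection{Asymptotic factorization of moments}
For real functions $f_1,\dots,f_m$ with a common majorant, put $c(f_1)=0$ and, for $m\ge2$,
\[
c(f_1,\dots,f_m)=\sum_{\tau\in\mathcal S_m}\ \sum_{\eta_1,\dots,\eta_{m-1}\in\Z^d\setminus\{0\}}\Theta(\eta)\prod_{j=1}^m\hat f_{\tau(j)}(\eta_j-\eta_{j-1}),
\]
with $\eta_0=\eta_m=0$. In particular
\begin{equation}\label{eq:c2}
c(f_1,f_2)=\sigma^2\sum_\xi\hat f_1(\xi)\hat f_2(-\xi)w(\xi).
\end{equation}
Summing over the partitions $\mathcal P$ of $\{1,\dots,m\}$, we set
\[
M_T(f_1,\dots,f_m)=\sum_{\mathcal P}\prod_{b\in\mathcal P}T\,c\big((f_j)_{j\in b}\big).
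\]
These are the moments that correspond to the cumulants $Tc$.

\begin{lemma}\label{lem:moments}
Let $f,f_1,\dots,f_m$ have majorant $F$, and write $V=V(F)$, $K=K(F)$ and $\gamma=(1-H)/2$. Let $q\geq2$ be even.
\begin{enumerate}
\item[(a)] For $m\ge2$, $|c(f_1,\dots,f_m)|\lesssim VK^{m-2}$. Moreover,
\[
\Ex\|X_If\|_q^q\lesssim(|I|V)^{q/2}+|I|VK^{q-2}.
\]
\item[(b)] If $|I|V+K\lesssim1$, then $\Ex\|X_If\|_q^{2q}\lesssim(|I|V)^2+|I|\|F\|_\infty^2$.
\item[(c)] If $T\ge1$ and $TV+K\lesssim1$, then $Z=\int_{\T^d}\prod_jX_Tf_j$ satisfies
\[
|\Ex Z-M_T(f_1,\dots,f_m)|\lesssim T^{-\gamma},\qquad \operatorname{Var}Z\lesssim T^{-\gamma}+T\|F\|_\infty^2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
As $B$ has stationary increments, we may take $I=[0,T]$. Expand $f_j$ in frequencies $\xi_j$. Integration in $x$ forces $\sum\xi_j=0$. Order the $m$ times by a permutation $\tau$ and put $\eta_j=\xi_{\tau(1)}+\dots+\xi_{\tau(j)}$. Summation by parts gives
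\begin{equation}\label{eq:loops}
\Ex Z=\sum_{\tau}\sum_\eta D_T(\eta)\prod_{j=1}^m\hat f_{\tau(j)}(\eta_j-\eta_{j-1}),\qquad D_T(\eta)=\int_{0<t_1<\dots<t_m<T}E(\eta,s)\dd t .
\end{equation}
Here $\eta$ runs over the loops $0=\eta_0,\eta_1,\dots,\eta_m=0$ in $\Z^d$ with nonzero steps. The zeros of a loop cut it into $k$ excursions $\eta^1,\dots,\eta^k$, each with at least two steps.

\medskip
{\sc Step 1.} Time integrals. Let $w_\eta=\prod_{j:\eta_j\ne0}w(\eta_j)$. We claim that, uniformly in $\eta$,
\begin{equation}\label{eq:factor}
D_T(\eta)\lesssim T^kw_\eta,\qquad D_T(\eta)=\frac{T^k}{k!}\prod_{l=1}^k\Theta(\eta^l)+O(T^{k-\gamma}w_\eta),
\end{equation}
the first for $T>0$ and the second for $T\ge1$. Call the gap $s_j$ inner if $\eta_j\ne0$ and outer otherwise. By \eqref{eq:LND}, integration over an inner gap costs $O(w(\eta_j))$. The other $k$ variables, namely $t_1$ and the outer gaps, cost at most $T$ each. This proves the first bound.

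The product $\prod_lE(\eta^l,s^l)$, where $s^l$ denotes the inner gaps of the $l$-th excursion, also obeys \eqref{eq:LND}. So for either integrand, the region where some inner gap exceeds $T^{\gamma/2}w(\eta_j)$, or some outer gap is smaller than $\sqrt T$, contributes $O(T^{k-1/2}w_\eta)$. Outside this region $|\eta_j|s_j\le T^{\gamma/2}$ for all $j$, because $\alpha>1$ and nonzero frequencies have length at least $1$. By \eqref{eq:cov}, the terms $\eta_j\cdot(B_{t_{j+1}}-B_{t_j})$ from different excursions then have covariance $O(T^{\gamma+H-1})=O(T^{-\gamma})$. Therefore
\[
E(\eta,s)=(1+O(T^{-\gamma}))\prod_lE(\eta^l,s^l)
\]
there, and we may replace $E$ by the product on the whole simplex. If the inner gaps have sum $S$, the other variables fill a volume $(T-S)_+^k/k!=T^k/k!+O(ST^{k-1})$. The last error integrates to $O(T^{k-1}w_\eta)$. This proves \eqref{eq:factor}.

\medskip
{\sc Step 2.} Frequency sums. For an excursion with $l\ge2$ steps,
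\begin{equation}\label{eq:excursion}
\sum_{\eta_1,\dots,\eta_{l-1}}F(\eta_{l-1})\prod_{j=1}^{l-1}F(\eta_j-\eta_{j-1})w(\eta_j)\le VK^{l-2}.
\end{equation}
Indeed, the sum is $\langle u,A^{l-2}u\rangle$, with $u=F\sqrt w$ and $A(\eta,\zeta)=\sqrt{w(\eta)}F(\eta-\zeta)\sqrt{w(\zeta)}$. Since $A\sqrt w\le K\sqrt w$, Schur's test bounds the norm of $A$ on $\ell^2(\Z^d\setminus\{0\})$ by $K$.

Suppose now that the sum is restricted so that one variable $\eta_i$ is determined by the preceding ones. Then it is at most
\begin{equation}\label{eq:constrained}
\|F\|_\infty^2K^{l-2}.
\end{equation}
To see this, bound the factor $F(\eta_{l-1})$ in front by $\|F\|_\infty$ and sum over $\eta_{l-1},\dots,\eta_1$ in this order. The variable $\eta_i$ costs $\|F\|_\infty$ and every other variable costs $K$.

\medskip
{\sc Step 3.} First moments. By \eqref{eq:factor} and \eqref{eq:excursion}, the loops with $k$ excursions contribute $O((TV)^kK^{m-2k})$ to \eqref{eq:loops}, where $1\le k\le m/2$. Together with \eqref{eq:excursion} this gives (a). Now insert the expansion \eqref{eq:factor}. Under the assumptions of (c), the errors sum to $O(T^{-\gamma})$. Choosing $\tau$ and the positions of the zeros amounts to choosing a partition into $k$ blocks, an order within each block, and one of the $k!$ orders of the blocks. So the main terms sum to $M_T$, which is $O(1)$.

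\medskip
{\sc Step 4.} Second moments. $\Ex Z^2$ is given by \eqref{eq:loops} for the $2m$ functions $f_1,\dots,f_m,f_1,\dots,f_m$, under the additional constraint
\[
0=\xi_1+\dots+\xi_m=\sum_{j=1}^{2m-1}\epsilon_j\eta_j,\qquad\epsilon_j=1_{\{\tau(j)\le m\}}-1_{\{\tau(j+1)\le m\}} .
\]
Fix $\tau$ and the positions of the zeros. If some block meets both halves of $\{1,\dots,2m\}$, its excursion has an inner index $i$ with $\epsilon_i=\pm1$. Take the last such index in that excursion. Given the other excursions, the constraint determines $\eta_i$ from the preceding variables. By \eqref{eq:constrained}, these terms contribute $O(T\|F\|_\infty^2)$. They include all loops with $k=1$, while the loops with $k\ge2$ contribute $O((TV)^2)$. This proves (b). If every block lies in one half, the constraint is automatic. As in Step 3, these terms sum to $M_T^2+O(T^{-\gamma})$, which completes (c).
\end{proof}

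\subsection{A strong law for spatial moments}
Put $T_n=\exp((\log n)^2)$, so that $T_{n+1}/T_n-1\lesssim(\log n)/n$. From now on, $n=n(T)$ is defined by $T_n\le T<T_{n+1}$. We call a deterministic sequence of functions $(f_n)$ \emph{admissible} if it has majorants $F_n$ with
\[
T_nV(F_n)+K(F_n)\lesssim1,\qquad T_n\|F_n\|_\infty^2\lesssim n^{-2},\qquad \sum_\xi F_n(\xi)\lesssim T_n^d .
\]

\begin{proposition}\label{prop:strong}
If $(f_{1,n}),\dots,(f_{m,n})$ are admissible, then almost surely
\[
\int_{\T^d}\prod_{j=1}^mX_Tf_{j,n}-M_{T_n}(f_{1,n},\dots,f_{m,n})\to0\qquad\text{as }T\to\infty .
\]
In particular, if $(f_n)$ is admissible and $q<\infty$, then almost surely
\begin{equation}\label{eq:as-bound}
\limsup_{T\to\infty}\|X_Tf_n\|_q\le C(d,H,q)\limsup_{n\to\infty}\Big(\sqrt{T_nV(F_n)}+K(F_n)\Big).
\end{equation}
\end{proposition}

\begin{proof}
Adding the majorants, we may assume that they coincide. Along $T=T_n$ the claim follows from Lemma~\ref{lem:moments}(c) and the Borel--Cantelli lemma, since $T_n^{-\gamma}+n^{-2}$ is summable. In particular, the norms $\|X_{T_n}f_{j,n}\|_q$ are almost surely bounded. By H\"older's inequality it remains to show that $\|X_{[T_n,T]}f_n\|_q\to0$ almost surely, for admissible $(f_n)$ and even $q$.

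Let $\mathcal D_l$ be the partition of an interval $I$ into $2^l$ equal intervals. For every $l_0$,
\begin{equation}\label{eq:chain}
\sup_{t\in I}\|X_{[\min I,t]}f\|_q\le\sum_{l=0}^{l_0}\max_{I'\in\mathcal D_l}\|X_{I'}f\|_q+2^{-l_0}|I|\|f\|_\infty .
\end{equation}
Take $I=[T_n,T_{n+1}]$, $f=f_n$ and $l_0=\lceil(d+2)\log_2T_n\rceil$, so that the last term tends to zero. By Lemma~\ref{lem:moments}(b),
\[
\Ex\max_{I'\in\mathcal D_l}\|X_{I'}f_n\|_q^{2q}\lesssim2^l\Big(\frac{\log n}{2^ln}\Big)^2+\frac{\log n}{n^3}\lesssim\frac{(\log n)^2}{n^2}.
\]
So the sum in \eqref{eq:chain} has $2q$-th moment $O((\log n)^{4q+2}n^{-2})$, which is summable. Finally, \eqref{eq:as-bound} follows from Lemma~\ref{lem:moments}(a).
\end{proof}

\subsection{The case $d<2+1/H$}\label{sec:sub}
Let $1\le p\le\infty$. Choose $\beta\in(0,1/4)$ with $d-\alpha\le2-4\beta$, and set
\[
N=T^{1/(2-\beta)},\qquad\rho=\psi_N*\mu_T,\qquad J_T=\sqrt T\,\nabla\Delta^{-1}(\rho-1).
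\]
Note that $S_{2-2\beta+\alpha}(N)\lesssim1$ and $S_\alpha(N)\lesssim N^{2-4\beta}$. The fields $(-\Delta)^{\beta/2}J_T$ and $(-\Delta)^{\beta/2}\rho$ have the form $X_Tf$. Up to constants, they have majorants $T^{-1/2}|\xi|^{\beta-1}|\hat\psi(\xi/N)|$ and $T^{-1}|\xi|^\beta|\hat\psi(\xi/N)|$. By Lemma~\ref{lem:VK}, the first satisfies $TV\lesssim1$ and $K\lesssim T^{-1/2}N^{1-\beta}\le1$, and the second satisfies $TV+K\lesssim N^{-\beta}$. Lemma~\ref{lem:moments}(a) and the Sobolev embedding give, for every even $q>2d/\beta$,
\begin{equation}\label{eq:holder}
\Ex\|J_T\|_{C^{\beta/2}}^q\lesssim1,\qquad\Ex\|\rho-1\|_\infty^q\lesssim N^{-\beta q/2}.
\end{equation}
By \eqref{eq:smooth} and Lemma~\ref{lem:transport}(d),
\[
\sqrt T\,W_p(\mu_T,1)-\|\dv J_T\|_{-1,p}\to0\quad\text{in probability.}
\]

Let $U$ be uniform on $\T^d$ and independent of $B$. By \eqref{eq:holder}, the fields $J_T(\cdot+U)$ are tight in $C(\T^d;\R^d)$. For smooth $f$ of mean zero, the pairing of $\dv J_T(\cdot+U)$ with $f(-\cdot)$ is $X_T(T^{-1/2}\psi_N*f)(U)$. We compute the joint moments of such pairings by Lemma~\ref{lem:moments}(c). A block of size $l\ge3$ contributes a factor $O(T^{1-l/2})$. So only partitions into pairs survive, and by \eqref{eq:c2} the moments converge to those of $\Xi$. Hence $J_T(\cdot+U)\to\nabla\Delta^{-1}\Xi$ in law in $C(\T^d;\R^d)$. The map $J\mapsto\|\dv J\|_{-1,p}$ is continuous on this space and translation invariant. The convergence in law follows.

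If $\|\rho-1\|_\infty\le1/2$, then $\sqrt T\,W_p(\mu_T,1)\le C+2\|J_T\|_\infty$. The complementary event has probability smaller than any power of $1/T$, and $W_p\le\sqrt d$. So all moments are bounded, and therefore converge.

\subsection{The case $d=2+1/H$}\label{sec:crit}
Call an integrand \emph{tangential} if $a_t(\theta)\cdot\theta=0$, and \emph{radial} if $a_t(\theta)$ is parallel to $\theta$. Let $G=\sW(\theta)$. Then $\kappa=\kappa_{d,p}$ is the infimum of $\|G+\sW(a)\|_{L^p(\PP)}$ over tangential $a$ with $[a]$ bounded.

\begin{lemma}\label{lem:dual}
There is a radial integrand $y$, with $[y]\in L^s(\PP)$ for all finite $s\le p'$, such that $\|\sW(y)\|_{L^{p'}(\PP)}\le1$ and $\Ex[G\cdot\sW(y)]=\kappa$.
\end{lemma}

\begin{proof}
Let $\mathcal V$ be the space of the variables $z+\sW(a)$, with $z\in\R^d$, $a$ tangential and $[a]$ bounded. Let $\tilde a$ be the integrand $a$ evaluated at the noise $-\sW$. Then $G+z+\sW(a)$ and $G-z+\sW(\tilde a)$ have the same $L^p$ norm. Averaging them shows that $\kappa$ is the $L^p$ distance from $G$ to $\mathcal V$. By the Hahn--Banach theorem there is a $\sW$-measurable $Y$ that annihilates $\mathcal V$, with $\|Y\|_{L^{p'}(\PP)}\le1$ and $\Ex[G\cdot Y]=\kappa$. In particular $\Ex Y=0$. Martingale representation and the Burkholder--Davis--Gundy (BDG) inequalities give $Y=\sW(y)$, with the stated integrability. Now $\Ex\iint y\cdot a=0$ for all $a$ as above. Taking for $a$ the tangential part of $y1_{\{|y|\le M\}}$, and letting $M\to\infty$, shows that $y$ is radial.
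\end{proof}

Given $0=t_0<\dots<t_m=1$ and a smooth odd function $u$ on $\Sp^{d-1}$, possibly vector valued, put $G_k[u]=\int_{(t_{k-1},t_k]\times\Sp_+}u\dd\sW$. An \emph{elementary} tangential (or radial) integrand is a finite sum
\begin{equation}\label{eq:elementary}
a_t(\theta)=\sum_{k,i}1_{(t_{k-1},t_k]}(t)\,h_{k,i}\big(G_1[u_0],\dots,G_{k-1}[u_0]\big)\,u_i(\theta).
\end{equation}
Here $u_0$ is smooth and odd, with values in some Euclidean space, and the $u_i$, $i\ge1$, are smooth odd tangential (or radial) vector fields. The $h_{k,i}$ are smooth and bounded, with bounded gradients.

For $1\le s<\infty$, elementary integrands of either type are dense among all integrands of that type, in the norm $\|[a]\|_{L^s(\PP)}$. Indeed, finite sums of terms $\zeta1_{(t,t']}u$, with $\zeta$ bounded and measurable at time $t$ and $u\in L^2(\nu)$, are dense. One projects $u$ on its tangential or radial part, approximates it by a smooth field with compact support in $\Sp_+$, and approximates $\zeta$ by a smooth cylindrical function. By the BDG inequalities, the stochastic integrals then converge in $L^s(\PP)$.

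\medskip
We now transfer elementary integrands to the torus. Set
\[
N=\frac{\sqrt{T_n}}{(\log T_n)^{1/4}},\quad r=\frac{\sqrt{T_n\log T_n}}{(2\pi)^{d/4}\,T},\quad\rho=\psi_N*\mu_T,\quad J_T=\frac1r\nabla\Delta^{-1}(\rho-1).
\]
Then $r/r_T\to(2\pi)^{-d/4}$ and $1/N=o(r)$. Also $\rho-1=(T_n/T)X_Tf_n$, where $f_n$ has majorant $T_n^{-1}|\hat\psi(\xi/N)|1_{\{\xi\neq0\}}$. By Lemma~\ref{lem:VK} this sequence is admissible, with $T_nV+K\lesssim N^2/T_n\to0$. Hence
\begin{equation}\label{eq:density}
\|\rho-1\|_2\to0\quad\text{almost surely.}
\end{equation}

\begin{proposition}\label{prop:transfer}
Let $a$ be an elementary tangential (respectively radial) integrand. There are smooth random vector fields $v_T$ on $\T^d$ that are divergence free (respectively gradients) and have the following property. Almost surely, the law of $(J_T(x),v_T(x))$ under the measure $\mathrm dx$ converges, with all moments, to the law of $(G,\sW(a))$.
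\end{proposition}

\begin{proof}
Let $a$ be as in \eqref{eq:elementary}. Put $b=\lceil\log T_n\rceil$ and $\Lambda=e^{\sqrt b}$, so that $\Lambda\ge n$ and $\log\Lambda=o(\log N)$. For large $n$, split $\Z^d\setminus\{0\}$ into
\[
A_0=\{0<|\xi|\le\Lambda\},\qquad A_k=\{\Lambda N^{t_{k-1}}<|\xi|\le N^{t_k}\}\quad(1\le k\le m),
\]
and the remaining set $A_*$. For $k\in\{0,\dots,m,*\}$ and smooth odd $u$, define the real field
\[
\cG_k[u](x)=\frac1r\sum_{\xi\in A_k}\frac{u(\xi/|\xi|)}{2\pi i|\xi|}\,\hat\rho(\xi)e^{2\pi i\xi\cdot x}.
\]
Then $J_T$ is the sum of all the $\cG_k[\theta]$. Each $\cG_k[u]$ has the form $X_Tf_n$ with, up to a constant, the majorant
\begin{equation}\label{eq:crit-majorant}
F_n(\xi)=(T_n\log T_n)^{-1/2}|\xi|^{-1}|\hat\psi(\xi/N)|1_{A_k}(\xi).
\end{equation}
Lemma~\ref{lem:VK} gives $T_nV(F_n)\lesssim1$ and $K(F_n)\lesssim N(T_n\log T_n)^{-1/2}\to0$. For $k\ne0$ we also have $T_n\|F_n\|_\infty^2\le\Lambda^{-2}$, so the sequence is admissible.

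\medskip
{\sc Step 1.} The fields $\cG_*[\theta]$ and $\cG_0[\theta]$ tend to zero almost surely in $L^q(\T^d)$, for all $q<\infty$. For $A_*$ we have $T_nV(F_n)\lesssim\log\Lambda/\log T_n\to0$, and \eqref{eq:as-bound} applies. For $A_0$, convolution with $\psi_N$ contracts $L^q$, so
\[
\|\cG_0[\theta]\|_q\lesssim Y_b:=\sup_{t\le e^{b+1}}\|X_tg_b\|_q,\qquad \hat g_b(\xi)=(be^b)^{-1/2}\frac{\xi}{i|\xi|^2}1_{A_0}(\xi).
\]
The function $g_b$ depends only on $b$. It satisfies $e^bV\lesssim b^{-1/2}$, $K\lesssim e^{-b/3}$ and $\|g_b\|_\infty\lesssim1$. For even $q\ge6$, \eqref{eq:chain} with $l_0=3b$ and Lemma~\ref{lem:moments}(a) give
\[
\|Y_b\|_{L^q(\PP)}\lesssim\sum_{l=0}^{3b}\Big(2^{l/q-l/2}b^{-1/4}+K^{1-2/q}\Big)+e^{-b}\lesssim b^{-1/4}.
\]
Thus $\sum_b\Ex Y_b^q<\infty$, and $Y_b\to0$ almost surely.

\medskip
{\sc Step 2.} Gaussian limit of the bands. Let $1\le k\le m$, and let $f_n,f_n'$ correspond to $\cG_k[u],\cG_k[u']$ with $u,u'$ scalar. By \eqref{eq:c2},
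\begin{align*}
T_n\,c(f_n,f_n')&=\frac{(2\pi)^{d/2}\sigma^2}{4\pi^2\log T_n}\sum_{\xi\in A_k}\frac{(uu')(\xi/|\xi|)}{|\xi|^d}\hat\psi(\xi/N)^2\\
&\to\frac{(2\pi)^{d/2}\sigma^2|\Sp^{d-1}|}{8\pi^2}(t_k-t_{k-1})\int uu'\dd\nu .
\end{align*}
Here replacing $\hat\psi(\xi/N)^2$ by $1$, and the sum by an integral, changes the sum by $O(1)$, and $\log N/\log T_n\to1/2$. Since $\alpha=d-2$ and $|\Sp^{d-1}|=2\pi^{d/2}/\Gamma(d/2)$, the constant in front equals $1$. For different bands $c(f_n,f_n')=0$. For three or more functions $T_nc\to0$, because $K(F_n)\to0$. By Proposition~\ref{prop:strong}, almost surely the joint law under $\mathrm dx$ of finitely many given fields $\cG_k[u]$ converges, with all moments, to that of the corresponding $G_k[u]$.

\medskip
{\sc Step 3.} Construction of $v_T$. Put $\tilde h_{k,i}=h_{k,i}(\cG_1[u_0],\dots,\cG_{k-1}[u_0])$. Define potentials
\[
P_{k,i}(x)=\frac1r\sum_{\xi\in A_k}\frac{m_i(\xi/|\xi|)}{-4\pi^2|\xi|^2}\,\hat\rho(\xi)e^{2\pi i\xi\cdot x},
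\]
with $m_i(\theta)=u_i\otimes\theta-\theta\otimes u_i$ in the tangential case and $m_i(\theta)=u_i\cdot\theta$ in the radial case. In the first case $P_{k,i}$ is a real skew matrix field, and its row-wise divergence is $\cG_k[u_i]$. In the second it is a real function with gradient $\cG_k[u_i]$. Accordingly, let
\[
v_T=\dv\sum_{k,i}\tilde h_{k,i}P_{k,i}\qquad\text{or}\qquad v_T=\nabla\sum_{k,i}\tilde h_{k,i}P_{k,i}.
\]
The first of these fields is divergence free by skew symmetry.

The fields $N^{-t_k}\nabla\cG_k[u_0]$ and $\Lambda N^{t_{k-1}}P_{k,i}$ again have a multiple of \eqref{eq:crit-majorant} as a majorant. By \eqref{eq:as-bound}, almost surely and for all $q<\infty$,
\[
\|\nabla\tilde h_{k,i}\|_q=O(N^{t_{k-1}}),\qquad\|P_{k,i}\|_q=O(\Lambda^{-1}N^{-t_{k-1}}).
\]
The product rule gives $\|v_T-\sum_{k,i}\tilde h_{k,i}\cG_k[u_i]\|_q=O(1/\Lambda)$. The claim now follows from Steps 1 and 2.
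\end{proof}

We conclude as follows; all statements hold almost surely. Let $a$ be elementary and tangential. Lemma~\ref{lem:transport}(a) with $j=r(J_T+v_T)$, together with \eqref{eq:density}, gives
\[
\limsup_{T\to\infty} W_p(\rho,1)/r\le\|G+\sW(a)\|_{L^p(\PP)}.
\]
Taking a minimizing sequence of integrands, the upper limit is at most $\kappa$.

Let $\ell=\liminf W_p(\rho,1)/r$. If $a$ is elementary and radial, and $v_T=\nabla\phi$, then $\int\phi(\rho-1)=-r\int v_T\cdot J_T$. Parts (b) and (c) of Lemma~\ref{lem:transport} give
\[
\Ex[G\cdot\sW(a)]\le
\begin{cases}
\ell\,\|\sW(a)\|_{L^{p'}(\PP)}&\text{if }p>1,\\
(1+\delta)\ell+C_\delta\|(|\sW(a)|-1)_+\|_{L^2(\PP)}&\text{if }p=1.
\end{cases}
\]
Let $a$ tend to the integrand $y$ of Lemma~\ref{lem:dual} along a sequence, with $s=p'$ if $p>1$ and $s=2$ if $p=1$. In the second case, let then $\delta\to0$. We obtain $\kappa\le\ell$. By \eqref{eq:smooth}, $W_p(\mu_T,1)/r_T\to(2\pi)^{-d/4}\kappa$.

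\begin{remark}\label{rem:kappa}
In \eqref{eq:kappa} we have $|a|\ge1$, with equality for $a=\theta$. So $\kappa_{d,2}=1$ by the It\^o isometry. A critical dimension satisfies $d\ge4$, and then $\kappa_{d,p}^2\le(d-2)/(d-3)$ for all $p$. Indeed, divide $[0,1]$ into $m$ equal intervals. On each of them use $a=P\theta/|P\theta|^2$, where $P$ projects on a hyperplane orthogonal to the value of the stochastic integral at the start of the interval. Then $\int|a|^2\dd\nu=(d-2)/(d-3)$. By orthogonality, $|\sW(a)|^2$ is the sum of the $m$ squared increments. These are i.i.d.\ multiples of $\chi^2_{d-1}$ variables, and their sum tends to $(d-2)/(d-3)$ in every $L^q(\PP)$, $q<\infty$.
\end{remark}

\subsection{The case $d>2+1/H$}\label{sec:super}
Put $L=T_n^{1/(d-\alpha)}$, so that $Lr_T\to1$. For $x\in\T^d$, magnify the empirical measure around $x$:
\[
\omega_T^x(f)=\frac{L^d}{T}\sum_{k\in\Z^d}\int_0^Tf\big(L(B_t+k-x)\big)\dd t,\qquad f\in C_c(\R^d).
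\]
For a fixed path, $x\mapsto\omega_T^x$ is a stationary random measure of unit intensity, defined on the probability space $(\T^d,\mathrm dx)$. We equip Radon measures with the vague topology.

\begin{proposition}\label{prop:local}
There is a random measure $\cI$, unique in law, with cumulants \eqref{eq:cumulants}. It is stationary and mixing, has unit intensity, and its law is invariant under $x\mapsto-x$. For $q<\infty$ and $R\ge1$,
\begin{equation}\label{eq:fluct}
\sup_{|f|\le1_{Q_R}}\Big\|\cI(f)-\int f\Big\|_{L^q(\PP)}\lesssim R^{(d+\alpha)/2}.
\end{equation}
Almost surely, the law of $\omega_T^x$ under $\mathrm dx$ converges to that of $\cI$, and the moments of each $\omega_T^x(Q_R)$ under $\mathrm dx$ stay bounded.
\end{proposition}

\begin{proof}
Suppose that each $f_j$ is bounded by $1$ and supported in some cube of side $R$. Condition successively on the past and use the first form of local non-determinism. The integral over $x$ in \eqref{eq:cumulants} is then bounded by
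\begin{equation}\label{eq:dominate}
R^d\prod_{j=1}^{m-1}\min\{1,CR^ds_j^{-Hd}\}.
\end{equation}
Since $Hd>1$, we obtain, with $C$ independent of $m$,
\begin{equation}\label{eq:k-bound}
|\mathsf k(f_1,\dots,f_m)|\le m!\,C^mR^{d+\alpha(m-1)}.
\end{equation}
So finite-dimensional distributions with these cumulants have some finite exponential moments. They are therefore determined by their moments, and polynomials are dense in their $L^2$ spaces. This proves uniqueness.

For $f\in C_c^\infty(\R^d)$, Poisson summation gives
\[
\omega_T^x(f)-\int f=\frac{T_n}TX_Tf_n(x),\qquad\hat f_n(\xi)=T_n^{-1}\hat f(-\xi/L)1_{\{\xi\ne0\}} .
\]
As $S_\alpha(L)\lesssim T_n$, the sequence $(f_n)$ is admissible by Lemma~\ref{lem:VK}. Self-similarity of $B$ gives $\Theta(L\eta)=L^{-\alpha(m-1)}\Theta(\eta)$. Hence, for $m\ge2$,
\[
T_n\,c(f_{1,n},\dots,f_{m,n})=L^{-d(m-1)}\sum_\tau\sum_{\eta\in(L^{-1}\Z^d\setminus\{0\})^{m-1}}\Theta(\eta)\prod_{j=1}^m\hat f_{\tau(j)}(\eta_{j-1}-\eta_j).
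\]
The summand is continuous where no $\eta_j$ vanishes, and is $O(\prod_jw(\eta_j)(1+|\eta_j|)^{-2d})$. Since $\alpha<d$, these Riemann sums converge to the corresponding integral. By Fourier inversion, that integral is $\mathsf k(f_1,\dots,f_m)$. Also $\mathsf k(f)=\int f$.

Choose a countable subset of $C_c^\infty(\R^d)$ that approximates every function in $C_c(\R^d)$ uniformly, with supports in a common compact set. By Proposition~\ref{prop:strong}, almost surely all joint moments of the variables $\omega_T^x(f)$, with $f$ in this subset, converge to those prescribed by \eqref{eq:cumulants}. So the laws of $\omega_T^x$ are tight, and every limit point has the prescribed moment measures. This proves existence and convergence, and shows that \eqref{eq:cumulants} holds for all bounded Borel functions with compact support.

The cumulants are invariant under translations and under $x\mapsto-x$, hence so is the law of $\cI$. If some, but not all, of the $f_j$ are translated by $z$, then $\mathsf k(f_1,\dots,f_m)\to0$ as $|z|\to\infty$, by dominated convergence and \eqref{eq:dominate}. Thus polynomials in the variables $\cI(f)$ decorrelate under large translations, and by density $\cI$ is mixing. Finally, \eqref{eq:fluct} follows from \eqref{eq:k-bound}, because $d+\alpha(m-1)\le m(d+\alpha)/2$ for $m\ge2$.
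\end{proof}

\begin{proposition}\label{prop:sandwich}
Almost surely,
\[
\mathsf c_p(\cI)\le\liminf_{T\to\infty}L^pW_p^p(\mu_T,1)\le\limsup_{T\to\infty}L^pW_p^p(\mu_T,1)\le\liminf_{R\to\infty}\Ex[\cC_R(\cI)],
\]
and $\mathsf c_p(\cI)<\infty$.
\end{proposition}

\begin{proof}
{\sc Step 1.} Upper bound. Fix $R\ge1$, and let $\chi$ be the uniform probability density on $Q_{R/L}\subset\T^d$. Transporting the restriction of $\mu_T$ to $x+Q_{R/L}$ to its mean on this cube costs at most $L^{-d-p}R^d\cC_R(\omega_T^x)$. Integrate over $x$ with weight $(L/R)^d$. By convexity of $W_p^p$,
\[
L^pW_p^p(\mu_T,\rho)\le\int_{\T^d}\cC_R(\omega_T^x)\dd x,\qquad\rho=\chi*\chi*\mu_T .
\]
The functional $\cC_R$ is continuous at measures that do not charge $\partial Q_R$, and $\cC_R(\omega)\le C(R)\omega(Q_R)$. By Proposition~\ref{prop:local}, the integral tends to $\Ex[\cC_R(\cI)]$ almost surely.

Next, $L\nabla\Delta^{-1}(\rho-1)=(T_n/T)X_Tf_n$, where $f_n$ has majorant $F_n(\xi)=LT_n^{-1}|\xi|^{-1}\hat\chi(\xi)^2$. Since $\sum\hat\chi^2=(L/R)^d$, Lemma~\ref{lem:VK} with $N=L/R$ gives
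\[
T_nV(F_n)\lesssim R^{2+\alpha-d},\qquad K(F_n)\lesssim R^{1+\alpha-d}.
\]
Also $T_n\|F_n\|_\infty^2\le L^2/T_n$, which is a negative power of $T_n$. So $(f_n)$ is admissible. By \eqref{eq:as-bound}, Lemma~\ref{lem:transport}(a) and the triangle inequality, almost surely
\[
\limsup_{T\to\infty}LW_p(\mu_T,1)\le\Ex[\cC_R(\cI)]^{1/p}+CR^{(2+\alpha-d)/2}<\infty .
\]
Let $R\to\infty$ along a sequence that realizes the lower limit.

\medskip
{\sc Step 2.} Lower bound. Fix a path for which Step 1 and Proposition~\ref{prop:local} hold, and a sequence of times that realizes the lower limit. Lift an optimal plan periodically, as in the proof of Lemma~\ref{lem:transport}, and magnify it around $x$. Under $\mathrm dx$, this gives a stationary coupling $\pi_T^x$ of $\omega_T^x$ with cost $L^pW_p^p(\mu_T,1)$, and these costs are bounded. The second marginal is fixed, so the laws of $(\omega_T^x,\pi_T^x)$ are tight. Let $(\cI,\pi)$ be a limit in law along a subsequence. Consider the pairs at distance larger than $M$ that have a point in a given compact set. By stationarity, their mean $\pi_T^x$-mass is $O(M^{-p})$, uniformly in $T$. So both marginals pass to the limit, and $\pi$ is a stationary coupling of $\cI$. By lower semicontinuity, its cost is at most the limit of the costs.
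\end{proof}

\subsection{Conclusion}
The case $d<2+\alpha$ was proved in Section~\ref{sec:sub}, and the almost sure limit for $d=2+\alpha$ in Section~\ref{sec:crit}. If $d>2+\alpha$, then $(d+\alpha)/2<d-1$. By Proposition~\ref{prop:local}, $\cI$ then satisfies the assumptions of Proposition~\ref{prop:cube} below, so $\limsup_R\Ex[\cC_R(\cI)]\le\mathsf c_p(\cI)$. With Proposition~\ref{prop:sandwich}, this gives the almost sure limit and \eqref{eq:cubes}.

Finally, $W_p\le W_q$ for $q\ge p$. So the upper bound in \eqref{eq:HMT} shows that all moments of $W_p(\mu_T,1)/r_T$ are bounded, and hence converge. The lower bound in \eqref{eq:HMT} shows that the limits of the moments are positive. \qed

\section{A result on stationary couplings in $\R^d$}\label{sec:cube}

A stationary coupling moves mass across the boundary of a large cube. We show that this mass can be kept inside at negligible cost. Nothing from Section~\ref{sec:proof} is used.

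\begin{proposition}\label{prop:cube}
Let $1\le p<\infty$, and let $\omega$ be a stationary random measure on $\R^d$ of unit intensity. Assume that its law is invariant under $x\mapsto-x$ and ergodic under integer translations, and that
\begin{equation}\label{eq:hyp}
\sup_{|f|\le1_{Q_R}}\Big\|\omega(f)-\int f\Big\|_{L^p(\PP)}=o(R^{d-1})\qquad\text{as }R\to\infty.
\end{equation}
Then $\limsup_{R\to\infty}\Ex[\cC_R(\omega)]\le\mathsf c_p(\omega)$.
\end{proposition}

\begin{proof}
Let $\pi$ be a stationary coupling of finite cost, with first marginal $\omega$. Put $v=y-x$. By stationarity, the intensity of $\pi$ is $\mathrm dy\,\lambda(\mathrm dv)=\mathrm dx\,\lambda(\mathrm dv)$ for a probability $\lambda$. The cost of $\pi$ is $\int|v|^p\dd\lambda$.

\medskip
{\sc Step 1.} Removing the drift. Replace $\pi$ by $\Pi(\omega)=\Ex[\pi\,|\,\omega]$, and then by $\frac12(\Pi(\omega)+\iota\Pi(\iota\omega))$, where $\iota$ is reflection in the origin. This preserves the marginals and the cost. Now $\lambda$ is symmetric, and $\pi$ is a function of $\omega$ that commutes almost surely with each translation. The variables $\int1_{k+[0,1)^d}(x)\,v\dd\pi$, $k\in\Z^d$, are therefore stationary, ergodic, integrable and centered. For every continuous $\Psi:Q_1\to\R^d$, the mean ergodic theorem and approximation by step functions give
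\begin{equation}\label{eq:drift}
R^{-d}\int1_{Q_R}(x)\,\Psi(x/R)\cdot v\dd\pi\to0\quad\text{in }L^1(\PP).
\end{equation}

\medskip
{\sc Step 2.} Folding. Let $\mathsf f:Q_{3R}\to Q_R$ act by reflection in the faces of $Q_R$, coordinate by coordinate. It is $1$-Lipschitz and fixes $Q_R$. Restrict $\pi$ to $x\in Q_R$. Replace the target $y$ by $y'=\mathsf f(y)$ if $y\in Q_{3R}$, and by a uniform point $y'$ of $Q_R$ otherwise. In the first case $|y'-x|\le|v|$. In the second case $|v|\ge R$ and $|y'-x|\le\sqrt d\,|v|$. We obtain a coupling $\pi_R$ of $\omega|_{Q_R}$ and a bounded density $g$ on $Q_R$, with
\begin{equation}\label{eq:fold-cost}
R^{-d}\,\Ex\int|x-y'|^p\dd\pi_R\le\int|v|^p\dd\lambda+o(1).
\end{equation}
Write $\pi=\pi_y(\mathrm dx)\dd y$, with probabilities $\pi_y$, and put $e(y)=\pi_y(Q_R)-1_{Q_R}(y)$. Up to an additive constant, $g$ is the image of $e1_{Q_{3R}}$ under $\mathsf f$.

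For $\Phi\in C^\infty(Q_1)$ of mean zero, let $\phi=R\Phi(\cdot/R)$ and
\[
\ell_R(\Phi)=R^{-d}\int_{Q_R}\phi\,g=R^{-d}\int_{Q_{3R}}(\phi\circ\mathsf f)\,e .
\]
Let $\mathcal B$ be the set of such $\Phi$ with $\|\nabla\Phi\|_{L^{p'}(Q_1)}\le1$. In the next two steps we prove that
\begin{equation}\label{eq:ell}
\Ex\sup_{\Phi\in\mathcal B}|\ell_R(\Phi)|^p\to0 .
\end{equation}

\medskip
{\sc Step 3.} For fixed $\Phi$, $\ell_R(\Phi)\to0$ in probability. Indeed,
\[
\ell_R(\Phi)=R^{-d}\omega(\phi1_{Q_R})+R^{-d}\int\big(\phi(y')-\phi(x)\big)\dd\pi_R .
\]
The first term tends to zero by \eqref{eq:hyp}. In the second, replace the integrand by $\nabla\Phi(x/R)\cdot v$. The error is always $O(|v|)$, and it is $O(|v|^2/R)$ if $y\in Q_R$. For given $v$, the proportion of $x\in Q_R$ with $x+v\notin Q_R$ is $O(|v|/R)$. So the mean total error is $O(\int|v|\min\{1,|v|/R\}\dd\lambda)=o(1)$, and \eqref{eq:drift} applies.

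\medskip
{\sc Step 4.} Compactness. Let $h$ range over the $2d$ hyperplanes that contain a face of $Q_R$. If exactly one of $x,y$ lies in $Q_R$, the segment $[x,y]$ meets one of them. Hence
\[
|e(y)|\le\sum_hq_h(y),\qquad q_h(y)=\pi_y\big(\{x:|x-y|\ge\dist(y,h)\}\big)\in[0,1].
\]
Let $\mathsf n$ be a unit normal to $h$. Since $0\le q_h\le1$, rearrangement on each line gives
\begin{equation}\label{eq:bathtub}
\Big(\int_\R q_h(z+s\mathsf n)\dd s\Big)^p\lesssim Z_h(z):=\int_\R|s|^{p-1}q_h(z+s\mathsf n)\dd s,\qquad z\in h .
\end{equation}
Put $Y_R=R^{1-d}\sum_h\int_{h\cap Q_{3R}}Z_h$. By stationarity, the integral of $Z_h$ over an axis-parallel unit cube of $h$ has one of $d$ fixed laws, and its mean is $\frac2p\int|v|^p\dd\lambda$. For $R\ge1$, $Y_R$ is bounded by a constant times an average of such variables. So $(Y_R)_{R\ge1}$ is uniformly integrable.

Let $\Phi_h^*$ be the supremum of $|\Phi|$ along lines normal to $h$, a function of $d-1$ variables. By \eqref{eq:bathtub} and H\"older's inequality,
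\begin{equation}\label{eq:trace}
|\ell_R(\Phi)|\lesssim Y_R^{1/p}\max_h\|\Phi_h^*\|_{L^{p'}}\lesssim Y_R^{1/p}\,\|\Phi\|_{L^{p'}(Q_1)}^{1/p}\|\nabla\Phi\|_{L^{p'}(Q_1)}^{1/p'} .
\end{equation}
The second inequality is trivial for $p=1$. For $p>1$ it follows from the bound $\sup|u|^{p'}\le\int|u|^{p'}+p'\int|u|^{p'-1}|u'|$ on each line, with the H\"older and Poincar\'e inequalities.

By \eqref{eq:trace} and uniform integrability, the convergence in Step 3 holds in $L^p(\PP)$. By the Rellich theorem, or the Arzel\`a--Ascoli theorem if $p=1$, the set $\mathcal B$ contains a finite $\delta$-net $\Phi_1,\dots,\Phi_m$ for the $L^{p'}$ norm. Applying \eqref{eq:trace} to the differences $\Phi-\Phi_i$, we get
\[
\sup_{\Phi\in\mathcal B}|\ell_R(\Phi)|\le\max_i|\ell_R(\Phi_i)|+C(\delta Y_R)^{1/p}.
\]
Letting $R\to\infty$ and then $\delta\to0$ proves \eqref{eq:ell}.

\medskip
{\sc Step 5.} The mean of $g$ is $\bar g=R^{-d}\omega(Q_R)$, and $\PP(\bar g<1/2)=o(R^{-p})$ by \eqref{eq:hyp}. We use \eqref{eq:cube-pde} and scaling when $\bar g\ge1/2$, and the diameter of $Q_R$ otherwise:
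\[
R^{-d}\,\Ex\big[W_p^p(g,\bar g1_{Q_R})\big]\lesssim\Ex\sup_{\Phi\in\mathcal B}|\ell_R(\Phi)|^p+R^p\,\PP(\bar g<1/2)\to0 .
\]
With \eqref{eq:fold-cost} and the triangle inequality, $\limsup_R\Ex[\cC_R(\omega)]\le\int|v|^p\dd\lambda$. It remains to take the infimum over $\pi$.
\end{proof}

\begin{remark}\label{rem:poisson}
A Poisson point process $\omega$ of unit intensity satisfies the assumptions when $d\ge3$, since the left side of \eqref{eq:hyp} is $O(R^{d/2})$. The reverse inequality $\mathsf c_p(\omega)\le\lim_R\Ex[\cC_R(\omega)]$ is contained in \cite[Theorems 1.1 and 1.2]{HW}. So the two constants agree for all $d\ge3$ and $1\le p<\infty$. This was known for $p=2$ \cite{GHT,HW}.
\end{remark}

\end{document}
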